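\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\ptwo}{\mathbb{P}^2}
\newcommand{\hd}{\mathcal{H}_{\mathbf d}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\im}{\mathrm{Im}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}

\title{Density of wandering domains in complex dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that wandering Fatou components appear near the generic homoclinic
tangencies of a dissipative horseshoe, in any holomorphic family of maps of a
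complex surface with enough independent multipliers. This covers the
endomorphisms of $\ptwo$ of any degree $d\ge2$, the H\'enon maps of any degree
$d\ge9$, and all but finitely many families of compositions of H\'enon maps.

In these families of automorphisms, every moderately dissipative map in the
bifurcation locus is a limit of maps with a wandering component. We also obtain
open sets of polynomial automorphisms of $\C^2$, and of endomorphisms of
$\ptwo$, in which the maps with a wandering component are dense. For
automorphisms this was conjectured by Berger and Biebler.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Implosion and wandering domains}
By Sullivan's theorem \cite{Sul}, every Fatou component of a rational map is
eventually periodic. This fails in dimension two. The first polynomial
counterexamples are the skew products of Astorg, Buff, Dujardin, Peters and
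Raissy \cite{ABDPR}, see also \cite{ABTP,ABT}. They rest on parabolic implosion
with a perturbation that changes at each iterate, a mechanism which Astorg and
Bianchi \cite{AB} have recently turned into a general non-autonomous Lavaurs
theorem. These examples need a fixed point with two neutral multipliers, so
they leave open how widespread the failure of Sullivan's theorem is.

A second source of examples comes from real dynamics. Developing a scenario of
Colli--Vargas \cite{CV} and Kiriki--Soma \cite{KS}, Berger and Biebler
\cite{BB} found wandering components for a dense subset of an open set of
\emph{real} H\'enon maps of degree $6$, see also the survey \cite{Ber}. Their
construction uses five independent real homoclinic tangencies and thick real
horseshoes. They conjectured that wandering components are also locally dense
among complex polynomial automorphisms.

In this paper we prove this conjecture. We show moreover that, apart from
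finitely many families of low degree, wandering components appear near
\emph{every} bifurcation of a moderately dissipative polynomial automorphism.
Our construction is of the second kind and does not use the estimates of
\cite{AB}. Implosion enters through the work of Dujardin and Lyubich \cite{DL},
who used it to create homoclinic tangencies.

\subsection{Homoclinic tangencies and main result}
Let $(f_a)_{a\in\Lambda}$ be a holomorphic family of holomorphic self-maps of a
complex surface, parametrized by a complex manifold. A Fatou component is
\emph{wandering} if its forward images lie in pairwise distinct components.

A saddle periodic point $p$ with multipliers $0<|\lambda|<1<|\mu|$ is
\emph{dissipative} if $|\lambda\mu|<1$. By a \emph{homoclinic orbit} we mean a
finite orbit from $W^u_\loc(p)\setminus\{p\}$ to $W^s_\loc(p)\setminus\{p\}$
along which the map is locally invertible. A homoclinic tangency is
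\emph{generic} if it is quadratic and unfolds with non-zero speed in some
direction of $\Lambda$, see Section \ref{ss:folds}. Our only assumption on the
family is the following.

\begin{itemize}
\item[(M)] Given infinitely many distinct saddle cycles which persist over a
ball of $\Lambda$, there are eight of them whose unstable multipliers satisfy
$\dd\mu_1\wedge\dots\wedge\dd\mu_8\not\equiv0$ on this ball.
\end{itemize}

\begin{thm}\label{th:main}
Let $(f_a)_{a\in\Lambda}$ satisfy {\rm(M)}. Assume that $f_{a_0}$ has a
dissipative saddle with a transverse homoclinic orbit and a generic homoclinic
tangency. Then there are parameters $a$, arbitrarily close to $a_0$, for which
$f_a$ has a wandering Fatou component.
\end{thm}

A single tangency is enough. It need not be robust, and no thickness or real
structure is assumed. As in \cite{CV,BB}, the wandering orbit follows a chain of
almost tangencies. From \cite{BB} we also take the idea of letting the return
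times grow geometrically, so that only the last few links of the chain have to
be adjusted at each step.

The new point is the way the links are produced. Two renormalized returns
create a sink whose basin has a hyperbolic boundary. In an unstable slice this
boundary encloses a domain, and the boundary of a plane domain meets each of its
small translates. This turns one tangency into two. One becomes the next link,
and the other is kept for the following step.

\subsection{Consequences}
For $\mathbf d=(d_1,\dots,d_r)$ with $d_i\ge2$, let $\hd$ be the family of maps
\[
f=H_r\circ\dots\circ H_1,\qquad H_i(x,y)=(P_i(x)-b_iy,\,x),\qquad
\deg P_i=d_i,\quad b_i\ne0.
\]
Such a map has degree $d=d_1\cdots d_r$ and Jacobian $b=b_1\cdots b_r$. Every
polynomial automorphism of $\C^2$ with positive entropy is conjugate to one of
them \cite{FM}. We will assume that
\begin{equation}\label{eq:deg}
(d_1-1)+\dots+(d_r-1)\ge8 .
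\end{equation}
This excludes finitely many $\mathbf d$. For $r=1$ it means $d\ge9$.

\begin{coro}\label{cor:tangency}
Assume \eqref{eq:deg}. Every $f\in\hd$ with $|b|<1$ and a homoclinic tangency
is a limit of maps of $\hd$ with a wandering Fatou component.
\end{coro}

Following \cite{DL}, a map is \emph{moderately dissipative} if $|b|<d^{-2}$,
and \emph{weakly stable} if no periodic point changes type in some neighbourhood
of it in $\hd$. The maps which are not weakly stable form the
\emph{bifurcation locus}.

\begin{coro}\label{cor:bif}
Assume \eqref{eq:deg}. Every moderately dissipative map in the bifurcation locus
of $\hd$ is a limit of maps of $\hd$ with a wandering Fatou component. This
holds in particular for every moderately dissipative map with a semi-parabolic
cycle.
\end{coro}

For the space $\End_d(\ptwo)$ of endomorphisms of degree $d$ there is no
restriction on the degree.

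\begin{coro}\label{cor:end}
Let $d\ge2$. If $f\in\End_d(\ptwo)$ has a dissipative saddle with a transverse
homoclinic orbit and a generic homoclinic tangency, then $f$ is a limit of maps
of $\End_d(\ptwo)$ with a wandering Fatou component.
\end{coro}

Our last statement combines Theorem \ref{th:main} with the robust tangencies
discovered by Buzzard \cite{Buz}. Its part on automorphisms is the conjecture of
Berger and Biebler recalled above.

\begin{coro}\label{cor:open}
For all sufficiently large $d_1$, $d_2$ and $d$, each of the spaces
$\mathcal H_{(d_1,d_2)}$ and $\End_d(\ptwo)$ contains a non-empty open set in
which the maps with a wandering Fatou component are dense.
\end{coro}

We do not claim that the number eight is optimal. Our method says nothing about
automorphisms of degree at most $4$, for which the existence of wandering
components is asked in \cite{BB}.

\subsection{Structure of the paper}
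Section \ref{s:prelim} describes horseshoes and tangencies in a form suited to
Cauchy estimates. In Section \ref{s:island} we pass from the given tangency to
one with better properties. Theorem \ref{th:main} is proved in Section
\ref{s:proof}, and the corollaries in Sections \ref{s:cor} and \ref{s:open}.

\section{Preliminaries and notations}\label{s:prelim}

We write $\D_r$ for the disc of radius $r$ centred at $0$, and $\dd$ for the
differential with respect to the parameter, which is often omitted from the
notation. The symbols $\lesssim$ and $\asymp$ denote inequalities up to
multiplicative constants. We work over a ball $\Lambda_0\subset\Lambda$, which
we shrink finitely many times without mention. Estimates are uniform on
$\Lambda_0$.

\subsection{Systems of branches}
We represent hyperbolic dynamics implicitly, as in \cite{HO,PY,BB}.

\begin{defi}
A \emph{system} consists of bounded convex domains $D\Subset D'\subset\C$, a
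chart $D'\times D'$ of the surface depending holomorphically on
$a\in\Lambda_0$, and a finite alphabet containing $0$ and $1$. Each letter $e$
comes with an integer $n_e\ge1$ and holomorphic maps
$A_e,B_e\colon\Lambda_0\times D'\times D'\to D$ such that
\begin{equation}\label{eq:cross}
f_a^{n_e}\big(A_e(x,y),y\big)=\big(x,B_e(x,y)\big),
\end{equation}
and $f_a^{n_e}$ is injective on the set of points $(A_e(x,y),y)$. The
\emph{strips}
\[
S_e^-=\{(A_e(x,y),y):x,y\in\overline D\},\qquad
S_e^+=\{(x,B_e(x,y)):x,y\in\overline D\}
\]
must satisfy $S_0^-\cap S_1^-=S_0^+\cap S_1^+=\emptyset$. The other strips may
overlap.
\end{defi}

The Birkhoff--Smale construction gives a system with two letters in a small
bidisc around any saddle with a transverse homoclinic orbit. The letter $1$
follows this orbit, extended at both ends by a long stay near the saddle. The
letter $0$ is a much longer stay near the saddle.

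By the Schwarz lemma there is $\tau<1$ such that every holomorphic map
$D'\times D'\to D$ is $\tau$-Lipschitz, for the hyperbolic distance of $D'$ and
the maximum distance on the product. Given a word $w=e_1\dots e_l$, of length
$|w|=l$, and $(x,y)\in D'\times D'$, the equations
\[
x_l=x,\quad y_0=y,\quad x_{i-1}=A_{e_i}(x_i,y_{i-1}),\quad
y_i=B_{e_i}(x_i,y_{i-1})\qquad(1\le i\le l)
\]
thus have a unique solution, holomorphic in $(a,x,y)$. We set $A_w(x,y)=x_0$ and
$B_w(x,y)=y_l$. Then \eqref{eq:cross} holds for $w$, with $n_w=\sum n_{e_i}$,
and we call this map the \emph{branch} $w$. The functions $A_w(\cdot,y)$ and
$B_w(x,\cdot)$ are univalent. We fix $y_\circ\in D$ and put
\[
u_w=\partial_xA_w(y_\circ,y_\circ),\qquad s_w=\partial_yB_w(y_\circ,y_\circ).
\]

A \emph{graph} is a holomorphic map $D'\to D$, seen either as a vertical curve
$x=g(y)$ or as a horizontal curve $y=h(x)$. Points of $D$ are constant graphs,
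and $\|\cdot\|$ is the supremum norm on $D$. The branch $w$ pulls back vertical
graphs by
\[
w^*g(y)=A_w(x,y),\qquad\text{where }x=g(B_w(x,y)).
\]
The push-forward $w_*h$ of a horizontal graph is defined symmetrically. An
infinite word $\xi=e_1e_2\dots$ defines the \emph{stable leaf}
$g_\xi=\lim(e_1\dots e_l)^*g$, which does not depend on $g$. It contains every
point whose orbit follows $\xi$. A finite word $q$ defines a saddle fixed point
of its branch, with multipliers $\lambda_q,\mu_q$. For $q=0$ we denote this
point by $p$, its multipliers by $\lambda,\mu$, and its local stable and
unstable manifolds by $g_*$ and $h_*$.

\begin{lem}\label{l:words}
The following hold uniformly in the words $v,w$, in $l\ge1$, and in the
variables in $\overline D$.
\begin{enumerate}
\item $|A_w(x,y)-A_w(x',y)|\asymp|u_w||x-x'|$ and
$|B_w(x,y)-B_w(x,y')|\asymp|s_w||y-y'|$.
\item $|u_{vw}|\asymp|u_vu_w|$ and $C^{-|w|}\le|u_w|\lesssim\tau^{|w|}$ for some
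$C$, and likewise for $s$. For each word $q$,
$|u_{q^l}|\asymp|\mu_q|^{-l}$ and $|s_{q^l}|\asymp|\lambda_q|^l$.
\item $\dd\log u_w=O(|w|)$ and
$\dd\log u_{vq^l}=\dd\log u_v-l\,\dd\log\mu_q+O(1)$.
\item For all graphs $g,g',h,h'$ we have, at every point of $D$,
\begin{align*}
|w^*g-w^*g'|&\lesssim|u_w|,& |(w0)^*g-(w1)^*g'|&\asymp|u_w|,\\
|w_*h-w_*h'|&\lesssim|s_w|,& |(0w)_*h-(1w)_*h'|&\asymp|s_w|.
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\delta_i$ be the distance between the points $(x_i,y_i)$ for two
choices of $(x,y)\in\overline D^2$. Then
$\delta_i\le\tau\max(\delta_{i-1},\delta_i,\delta_{i+1})$ for $0<i<|w|$, so
$\delta_i\lesssim\tau^{\min(i,|w|-i)}$. The Jacobian of the branch $w$ is a
product along the orbit, so it is constant up to a bounded factor. By
\eqref{eq:cross} it equals $\partial_yB_w/\partial_xA_w$. By Koebe's theorem
$\partial_yB_w$ has bounded distortion in $y$, hence so does $\partial_xA_w$.
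Koebe's theorem for $A_w(\cdot,y)$ now gives the first estimate. The second is
symmetric.

(2) Implicit differentiation gives
\[
\partial_xA_{vw}=\frac{\partial_xA_v\,\partial_xA_w}{1-\partial_xB_v\,\partial_yA_w}.
\]
The product in the denominator is the multiplier of a map $D'\to D$ at its fixed
point, so its modulus is at most $\tau$. This proves the first estimate, and the
lower bound on $u_w$ follows. For fixed $y$ each map $x_i\mapsto x_{i-1}$ sends
$D'$ to $D$, whence the upper bound. At the fixed point of $q$, with unstable
manifold $h$, we have in the same way
$\mu_q^{-l}=\partial_xA_{q^l}/(1-h'\,\partial_yA_{q^l})$. The statements on $s$
are symmetric.

(3) Apply the gradient estimate for harmonic functions to the logarithms of the
inequalities in (2).

(4) The upper bounds follow from (1). The values at $y$ of $(w0)^*g$ and
$(w1)^*g'$ are $A_w(x,y)$ and $A_w(x',y)$, with $(x,B_w(x,y))\in S_0^-$ and
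$(x',B_w(x',y))\in S_1^-$. These strips are disjoint and $B_w$ is uniformly
Lipschitz, so $|x-x'|\gtrsim1$ and (1) applies. Horizontal graphs are treated in
the same way.
\end{proof}

\subsection{Folds}\label{ss:folds}
A \emph{fold} at $a_0$ is an iterate $\Phi=(\Phi^1,\Phi^2)$ of $f_a$ which maps
a neighbourhood of a point $(x_*,h_*(x_*))\ne p$ of $D^2$ biholomorphically into
$D^2$, and such that
\[
\Delta(x)=\Phi^1(x,h(x))-g\big(\Phi^2(x,h(x))\big)
\]
has a zero of order exactly two at $x_*$ when $(a,h,g)=(a_0,h_*,g_*)$.

For $(a,h,g)$ near this point of $\Lambda\times H^\infty(D)^2$, the function
$\Delta$ has a unique critical point $\hat x=\hat x(h,g)$ near $x_*$. We set
\[
\hat y=\Phi^2(\hat x,h(\hat x)),\qquad V(h,g)=\Delta(\hat x),\qquad R=V(h_*,g_*).
\]
The functions $\hat x,\hat y,V$ are holomorphic in $(a,h,g)$, with bounded first
and second derivatives. The equation $V(h,g)=0$ says that the image of $h$ is
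tangent to $g$.

The fold, or the corresponding tangency, is \emph{generic} if
$\dd R(a_0)\ne0$. Since $\dd R(a_0)=\dd\Delta(x_*)$, the line spanned by this
form is unaffected by changes of coordinates. In particular, a zero of
$V(v_*h_*,w^*g_*)$ with non-zero differential gives a generic fold, namely the
composition of the branch $v$, of $\Phi$ and of the branch $w$.

As $\hat x$ is a critical point, we have
\begin{equation}\label{eq:dV}
\partial_gV\cdot\dot g=-\dot g(\hat y),\qquad
\partial_hV\cdot\dot h=\beta\,\dot h(\hat x).
\end{equation}
Here $\beta=\partial_y(\Phi^1-g\circ\Phi^2)$. It does not vanish, because
$\Phi^1-g\circ\Phi^2$ is a submersion whose derivative along $h$ is zero at
$\hat x$. Taylor's formula and Lemma \ref{l:words}(4) give, for long words $w$
and whenever $V$ is defined,
\begin{equation}\label{eq:sep}
\begin{aligned}
|V(h,(w0)^*g)-V(h,(w1)^*g')|&\asymp|u_w|,\\
|V((0w)_*h,g)-V((1w)_*h',g)|&\asymp|s_w|.
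\end{aligned}
\end{equation}

\section{A strongly dissipative system with an island}\label{s:island}

\begin{defi}
A system has an \emph{island} if there is a disc $D_\circ\subset D$ with the
following property. For every $a\in\Lambda_0$ there is an open set $O$, with
$D_\circ\times D\subset O\subset D^2$, whose first projection is relatively
compact in $D$, and such that every point of $\partial O\cap D^2$ lies on a
stable leaf.
\end{defi}

This section proves the following reduction.

\begin{prop}\label{p:reduction}
Under the assumptions of Theorem \ref{th:main}, there are parameters $a_0'$
arbitrarily close to $a_0$, and systems over small balls around them, such that
\begin{itemize}
\item[(H1)] there is a generic fold at $a_0'$;
\item[(H2)] $|s_w|\le|u_w|^{100}$ for every word $w$;
\item[(H3)] there is an island;
\item[(H4)] there are eight words $q$ in the letters $0,1$ for which the forms
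$\nu_q=\dd\log\mu_q/\log|\mu_q|$ are linearly independent at $a_0'$.
\end{itemize}
\end{prop}

\subsection{Two independent folds}

\begin{lem}\label{l:generic}
Assume {\rm(M)}. If a system has a generic fold at $a_0$, then it satisfies
{\rm(H1)} and {\rm(H4)} at parameters arbitrarily close to $a_0$.
\end{lem}

\begin{proof}
The words $0^n1$ define infinitely many distinct saddles. By (M), (H4) holds
outside a proper analytic set $Z$. By \eqref{eq:sep}, the function
$R_n=V(h_*,(0^n1)^*g_*)$ satisfies $|R_n-R|\asymp|\mu|^{-n}$. In a small
polydisc around $a_0$, the sets $\{R_n=0\}$ are therefore connected smooth
hypersurfaces, which converge to $\{R=0\}$ and are disjoint from it. Only
finitely many of them lie in $Z$. For large $n$, any point of
$\{R_n=0\}\setminus Z$ has the required properties.
\end{proof}

We now create a second tangency by varying the ratio of the exponents along the
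first one. This mechanism is classical, see \cite{BMP,Duj}.

\begin{lem}\label{l:two}
Assume {\rm(H1)} and {\rm(H4)} at $a_0$. At some parameters arbitrarily close to
$a_0$, the system has two folds whose functions $R_1,R_2$ have independent
differentials.
\end{lem}

\begin{proof}
Put $\nu^s=\dd\log\lambda/\log|\lambda|$. By (H4) we can choose $q$ with
$\nu_q-\nu^s\notin\C\,\dd R$ at $a_0$. Fix a large $m$ and let
$R'=V(h_*,g_{0^mq^\infty})$. The smooth hypersurface $\Sigma=\{R'=0\}$ contains
a point $a_1$, close to $a_0$, at which $\nu_q-\nu^s$ is non-zero on $T\Sigma$.

Let $e\in\{0,1\}$ differ from the first letter of $q$, and set
$R''=V((10^k)_*h_*,(0^mq^ne)^*g_*)$. By \eqref{eq:sep},
\[
R''-R'=\gamma\lambda^k-\gamma'\mu_q^{-n},
\]
where $\gamma,\gamma'$ are holomorphic and $|\gamma|\asymp|\gamma'|\asymp1$
uniformly for large $k,n$. Choose $n=n(k)$ and a branch of the logarithm so that
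$L=\log(\gamma\lambda^k\mu_q^n/\gamma')$ is bounded at $a_1$. As $k\to\infty$,
$L/k$ converges to a function which vanishes at $a_1$ and has differential
$(\nu^s-\nu_q)\log|\lambda|$ there. Hence $L|_\Sigma$ has a zero close to $a_1$,
with non-zero differential. At this point $R'$ and $R''$ vanish and their
differentials are independent. Such a point persists when $g_{0^mq^\infty}$ is
replaced by $(0^mq^l)^*g_*$ with $l$ large.
\end{proof}

\subsection{The return map}
Our one-dimensional model is
\[
P_t(X)=tX^2(2-X^2),\qquad t_0=(1+\sqrt2)^{1/2},\qquad P=P_{t_0}.
\]
The next lemma is the usual renormalization near a tangency \cite{PT}, performed
at two folds in turn. See \cite{GLT} for the real case.

\begin{lem}\label{l:renorm}
Assume that $|\lambda\mu|<1$ and that there are two folds at $a_0$ as in Lemma
\ref{l:two}. There are a disc $T\ni t_0$ and embeddings $a_n\colon T\to\Lambda$,
converging uniformly to $a_0$, with the following property. In suitable charts,
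an iterate $F_{n,t}$ of $f_{a_n(t)}$ converges to $(X,Y)\mapsto(P_t(X),0)$,
locally uniformly on $T\times\C^2$. It is injective on any given bounded set for
large $n$.
\end{lem}

\begin{proof}
Index the folds $\Phi_i$ by $i\in\mathbb Z/2\mathbb Z$, and let $x_i(a),y_i(a)$
be their points $\hat x,\hat y$ at $(h_*,g_*)$. Put $\sigma=\mu^{-n}$. By Lemma
\ref{l:words},
\[
A_{0^n}(x,y)=g_*(y)+\sigma\alpha_n(x,y),\qquad B_{0^n}(x,y)=h_*(x)+O(\lambda^n),
\]
with $\alpha_n$ bounded and $|\partial_x\alpha_n|\asymp1$. We pass to a
subsequence along which $\alpha_n$ converges to some $\alpha$. Since
$|\lambda\mu|<1$, there are $\eps_n>0$ with $\lambda^n\sigma=o(\eps_n)$ and
$\eps_n=o(\sigma^2)$ near $a_0$. At the $i$-th fold we use the coordinates
\[
x=x_i+\sigma X,\qquad y=B_{0^n}(x,y_{i-1})+\eps_nY.
\]
For bounded $(X,Y)$, the point $(x',y')=\Phi_i(x,y)$ satisfies
\[
y'=y_i+\gamma_i'\sigma X+o(\sigma),\qquad
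x'-g_*(y')=\rho_i+\gamma_i\sigma^2X^2+o(\sigma^2).
\]
Here $\gamma_i\ne0$ and $\gamma_i'$ depend only on $a$, and
$\rho_i=R_i+O(\lambda^n)$ is the value at $X=Y=0$. The image of $(x',y')$ by the
branch $0^n$ has coordinates $(X',Y')$ at the other fold, where
$x'-g_*(y')=\sigma\alpha_n(x_{i+1}+\sigma X',y')$. Set
$\tilde R_i=\rho_i-\sigma\alpha_n(x_{i+1},y_i)$. As long as
$\sigma^{-2}\tilde R_i$ is bounded, we get
\[
\partial_x\alpha\cdot X'=\gamma_iX^2-\gamma_i'\,\partial_y\alpha\cdot X
+\sigma^{-2}\tilde R_i+o(1),\qquad Y'=O(\lambda^n\sigma/\eps_n)=o(1),
\]
the derivatives of $\alpha$ being taken at $(x_{i+1},y_i)$.

Since $\tilde R_i=R_i+O(\sigma)$, the functions $\tilde R_1,\tilde R_2$ are
coordinates on a fixed two-dimensional slice through $a_0$. On this slice we can
give $\mu(a_0)^{2n}\tilde R_i$ any bounded values. The corresponding parameter
is exponentially close to $a_0$, so $\sigma\mu(a_0)^n\to1$. The limits of the
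two transitions are thus quadratic polynomials with arbitrary constant terms.
After fixed affine changes of $X$, their composition is $(X^2+c_1)^2+c_2$ with
$(c_1,c_2)$ arbitrary.

For $c_1=-t^{2/3}$ and $c_2=-c_1^2$, this polynomial is linearly conjugate to
$P_t$. This defines $a_n(t)$. The charts extend holomorphically to nearby
parameters, since $c_1$ is a holomorphic function of $a$. Finally, $F_{n,t}$ is
a composition of injective maps.
\end{proof}

\subsection{The island}
The critical orbits of $P$ are $0\mapsto0$ and
$\pm1\mapsto t_0\mapsto-t_0\mapsto-t_0$, and $-t_0$ is repelling. On a simply
connected domain avoiding $\{0,\pm t_0\}$, the inverse branches of $P^n$ are
univalent. As $P$ is postcritically finite, their derivatives tend to $0$
locally uniformly as $n\to\infty$.

\begin{lem}\label{l:island}
Every holomorphic family of injective maps $F$, sufficiently close to
$(P(X),0)$ on a sufficiently large bidisc, has a system satisfying {\rm(H2)} and
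{\rm(H3)}. Its chart does not depend on $F$, and $D^2$ contains the point
$(X,Y)=(1,0)$.
\end{lem}

\begin{proof}
We have $|P|<0.04$ on $\overline\D_{0.1}$ and $|P|>0.9$ on $\partial\D_{0.6}$.
Consider
\[
\Gamma=\{X:0.1\le|P^n(X)|\le0.6\text{ for all }n\ge0\},\qquad
G=\C\setminus\big((-\infty,0]\cup[t_0,\infty)\big).
\]
The set $\Gamma$ is compact and forward invariant. Its negative points have
positive images, so $\Gamma\subset G\cup P^{-1}(G)$. Hence there is an open set
$G_0\Subset G$ which every orbit in $\Gamma$ visits infinitely often.

Choose $G_0\Subset G_1\Subset G$ and a Riemann map $\psi\colon\D_1\to G$. Take
$D=\D_r$ and $D'=\D_{r'}$, with $r<r'<1$ and
$\overline{G_1}\cup\{1\}\subset\psi(D)$. Our chart is $(X,Y)=(\psi(x),y)$.

Call an inverse branch $\phi$ of some $P^n$ on $G$ \emph{admissible} if
$\phi(\psi(D'))\Subset\psi(D)$. For $F$ close to $(P,0)$, such a branch defines
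a letter: we invert the first coordinate of $F^n$ near $\phi(\psi(D'))$. The set
$\psi(D)$ meets the Julia set at $1$, so some $P^n$ has two distinct admissible
branches. These are our letters $0$ and $1$. Their strips $S^-$ are disjoint,
and so are their strips $S^+$ since $F$ is injective.

The inverse branch of $P$ on $\D_{0.9}$ which sends $0$ to $\sqrt2$ has an image
disjoint from $\{0,\pm t_0\}$. Pulling back further, we find an inverse branch
$\chi$ of some $P^m$ with $\chi(\D_{0.8})\Subset\psi(D)$. Let
$K=\chi(\Gamma)\cup(\Gamma\cap\overline{G_1})$, a compact subset of $\psi(D)$.
Each point of $K$ visits $G_0$ at arbitrarily large times, so it lies in
$\phi(G_0)$ for an admissible branch $\phi$ of some $P^n$ with $n\ge m$. Finitely
many of these sets cover $K$. Let $N$ be their union, and add the corresponding
letters to the alphabet.

As $F\to(P,0)$, the Jacobians of the letters tend to $0$, while their
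derivatives stay bounded by some $C$. Now $s_w/u_w$ is a value of the Jacobian
of the branch $w$, and $|u_w|\ge C^{-|w|}$ by \eqref{eq:cross}. This gives (H2).

Write $X_n$ for the first coordinate along an orbit of $F$. Let $O_0$ be the
open set of points of $\D_{0.6}\times D$ for which $X_n$ stays in $\D_{0.6}$ and
eventually enters $\D_{0.1}$. For a boundary point of $O_0$ in $\C\times D$, all
$|X_n|$ are at most $0.6$. They are then smaller than $0.6$, because $|P|>0.9$
on $\partial\D_{0.6}$. As the point is not in $O_0$, they are all at least
$0.1$. By compactness, all the $X_n$ are arbitrarily close to $\Gamma$ when $F$
is close enough to $(P,0)$. Set
\[
O=\big(\chi(\D_{0.8})\times D\big)\cap F^{-m}(O_0).
\]
Then $\chi(\D_{0.05})\times D\subset O\subset\chi(\D_{0.7})\times D$, and $F^m$
maps the boundary points of $O$ in $\C\times D$ to boundary points of $O_0$.

For such a point, $X_0$ is close to $\chi(\Gamma)$, so $X_0\in N$. Suppose that
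$X_i\in N$. The orbit then follows one of the letters for a time $n\ge m$, after
which $X_{i+n}$ is in $G_1$ and close to $\Gamma$. Hence $X_{i+n}\in N$. By
induction the point lies on a stable leaf, which proves (H3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:reduction}]
The assumptions provide a system with a generic fold and $|\lambda\mu|<1$. We
apply Lemmas \ref{l:generic}, \ref{l:two} and \ref{l:renorm} in turn. For $t$
near $t_0$ and large $n$, Lemma \ref{l:island} gives a new system near $a_n(t)$,
satisfying (H2) and (H3). By Lemma \ref{l:generic} it is enough to find a
generic fold for it.

Let $p_t$ be the periodic point of $P_t$ given by the new letter $0$, and
$\zeta_t$ the fixed point near $-t_0$. The function
$P_t(-t)+t=t(1+2t^2-t^4)$ has a simple zero at $t_0$. Hence so do $t+\zeta_t$
and $P_t^2(1)-\zeta_t=P_t(-t)-P_t(\zeta_t)$.

Take an iterated preimage of $p_{t_0}$ close to $-t_0$. Its orbit contains no
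critical point, so it can be followed holomorphically in $t$. Its pull-backs
$z_l(t)$ by the inverse branch fixing $\zeta_t$ converge uniformly to $\zeta_t$.
Thus $P_t^2(1)-z_l(t)$ has a simple zero $t_1$, as close to $t_0$ as we wish.
For a suitable $k$, the function $P_t^k(X)-p_t$ then has a zero at
$(t,X)=(t_1,1)$ which has order two in $X$ and order one in $t$.

As $n\to\infty$, the local stable and unstable manifolds of the letter $0$
converge to $\{X=p_t\}$ and $\{Y=0\}$. By Hurwitz's theorem, $F^k_{n,t}$ is a
generic fold for some $t$ close to $t_1$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{s:proof}

By Proposition \ref{p:reduction} we may assume (H1)--(H4) at $a_0$. In Section
\ref{ss:doubling} we use the island to double a tangency. In Section
\ref{ss:parameter} we repeat this infinitely often and obtain the parameter. In
Section \ref{ss:orbit} we follow an open set along the resulting chain, and in
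Section \ref{ss:end} we check that it wanders.

\subsection{Doubling a tangency}\label{ss:doubling}
In this subsection the parameter is fixed, and the constants do not depend on
it.

\begin{lem}\label{l:double}
There is $M>0$ with the following property. Let $h$ be the push-forward of a
graph by $10^k$. Let $w$ be a word which begins with sufficiently many zeros and
satisfies $|u_w|\ge M|\lambda|^k$. Then there are infinite words $\xi,\xi'$ with
\[
|V(h,g_{w\xi})-V(h_*,g_{w\xi'})|\lesssim|u_ws_w|.
\]
\end{lem}

\begin{proof}
Let $\Omega\Subset D$ be the component of $\{x:(x,B_w(x,y_\circ))\in O\}$ which
contains $D_\circ$. If $x\in\partial\Omega$, then $x=g_\xi(B_w(x,y_\circ))$ for
some $\xi$. When $y_\circ$ is replaced by any $y\in D$, the solution of this
fixed point equation moves by $O(s_w)$. Hence
$\|g_{w\xi}-w^*x\|\lesssim|u_ws_w|$. It is therefore enough to prove that
$\varphi_0(\partial\Omega)$ meets $\varphi_1(\partial\Omega)$, where
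\[
\varphi_0(x)=V(h_*,w^*x),\qquad\varphi_1(x)=V(h,w^*x).
\]

Let $x_\circ$ be the centre of $D_\circ$ and
$\kappa=\varphi_1(x_\circ)-\varphi_0(x_\circ)$. By \eqref{eq:sep},
$|\kappa|\asymp|\lambda|^k$. By \eqref{eq:dV}, we have
$|\varphi_i'|\asymp|u_w|$ and $|\varphi_1'-\varphi_0'|\lesssim|u_w\lambda^k|$ on
$D$. So $\varphi_0(D_\circ)$ contains a disc of radius $\gtrsim|u_w|$ around
$\varphi_0(x_\circ)$, and for large $M$ this disc contains $\varphi_1(x_\circ)$.
Moreover, as $u_w$ is small,
\begin{equation}\label{eq:shift}
\re(\varphi_1/\kappa)>\re(\varphi_0/\kappa)\quad\text{on }\overline\Omega.
\end{equation}

Let $K_i$ be the union of $\varphi_i(\overline\Omega)$ and of the bounded
components of its complement. It is a continuum with connected complement, so
$\partial K_i$ is connected. Since $\varphi_i$ is open,
$\partial K_i\subset\varphi_i(\partial\Omega)$. We have seen that $K_0$ meets
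$K_1$.

Suppose that $\partial K_0\cap\partial K_1=\emptyset$. By \eqref{eq:shift}, a
point of $K_1$ maximizing $\re(\cdot/\kappa)$ is outside $K_0$. So all of
$\partial K_1$ is outside $K_0$, and therefore $K_0\subset K_1$. But a point of
$K_0$ minimizing $\re(\cdot/\kappa)$ is outside $K_1$, again by
\eqref{eq:shift}. This is a contradiction.
\end{proof}

\subsection{Choosing the parameter}\label{ss:parameter}
Take a large $\ell_0$ and put
\[
\ell_j=(7/4)^j\ell_0,\qquad\eta_j=e^{-\ell_j}.
\]
From now on, implicit constants are independent of $j$ and $\ell_0$, and $o(1)$
tends to $0$ as $\ell_0\to\infty$, uniformly in $j$. The exponents below are
chosen so that
\begin{equation}\label{eq:exp}
\eta_{j-1}^{35}=\eta_j^{20},\qquad\eta_{j+1}^{200}=\eta_j^{350},\qquad
\eta_{j+6}^{14}\le\eta_j^{402}.
\end{equation}

We will construct parameters $a_j$, infinite words $\omega_j$, and finite words
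$c_j$ ending with $10^{k_j}$. The wandering orbit will follow
$c_2,\Phi,c_3,\Phi,\dots$, while $\omega_j$ records the tangency kept in reserve
after step $j$. Given $c_1,\dots,c_{j+1}$ and $\omega_j$, set
$h_i=(c_i)_*y_\circ$ and define vertical graphs by descending induction:
\[
g_{j+1}^j=g_{\omega_j},\qquad
g_i^j=c_{i+1}^*\,\hat x(h_{i+1},g_{i+1}^j)\quad(1\le i\le j).
\]
Thus $g_i^j$ is the curve that $\Phi(h_i)$ should touch in order to reach the
next critical point. For $1\le i\le j$, consider the holomorphic functions on
$\Lambda_0$
\[
R^j=V(h_*,g_{\omega_j}),\qquad E_i^j=V(h_i,g_i^j),\qquad
G_i^j=\eta_i^{-35}(E_i^j-R^j).
\]
Let $U_j$ be the ball of centre $a_{j-1}$ and radius $1/\ell_j$, and let
$I_j=\{i\ge1:j-5\le i\le j\}$. By Lemma \ref{l:words}(3), if $|w|=O(\ell_j)$
then $|u_w|$ is constant on $U_j$ up to a bounded factor. The same is true of
$|\lambda|^k$ if $k=O(\ell_j)$.

We start with $\omega_0=0^\infty$ and $c_1=10^{k_1}$, where
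$|\lambda(a_0)|^{k_1}\asymp\eta_1^{35}$. We put $\theta_0=\dd R(a_0)$.

\begin{prop}\label{p:induction}
If $\ell_0$ is large, we can choose $a_j,\omega_j,c_{j+1}$ for all $j\ge1$ so
that
\begin{itemize}
\item[(a)] $|a_j-a_{j-1}|\le\eta_j^{14}$;
\item[(b)] on $U_j$ we have $|\lambda|^{k_{j+1}}\asymp\eta_{j+1}^{35}$,
$|u_{c_{j+1}}|\ge\eta_j^{49.7}$ and $|s_{c_{j+1}}|\le\eta_{j+1}^{400}$;
\item[(c)] $\omega_{j-1}$, $\omega_j$ and $c_{j+1}$ have a common prefix $v_j$
with $|u_{v_j}|\asymp\eta_j^{34}$ on $U_j$;
\item[(d)] $G_j^j=O(1)$ on $U_j$, and $\theta_j=\ell_j^{-1}\dd G_j^j(a_{j-1})$
is at distance $\gtrsim1$ from the span of $\theta_0$ and of the $\theta_i$ with
$i\in I_j\setminus\{j\}$;
\item[(e)] $R^j(a_j)=0$, and $E_i^j(a_j)=0$ for $i\in I_j$.
\end{itemize}
\end{prop}

We first record some consequences of (a)--(c). The balls $U_j$ are nested. The
words $v_j$ have length $\gtrsim\ell_0$, so all the $\omega_j$ and $c_{j+1}$
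with $j\ge1$ begin with $\gtrsim\ell_0$ zeros. Hence all the graphs above are
$o(1)$-close to $h_*$ or $g_*$. In particular our functions are well defined,
$E_i^j$ and $R^j$ are uniformly Lipschitz in $a$, and $R^j=R+o(1)$ on
$\Lambda_0$.

The map $g\mapsto c_{i+1}^*\hat x(h_{i+1},g)$ has Lipschitz constant
$O(u_{c_{i+1}})\le1$. By (c), we thus have on $U_j$
\begin{equation}\label{eq:change-g}
\|g_i^j-g_i^{j-1}\|\le\|g_j^j-g_{\omega_{j-1}}\|\lesssim\eta_j^{34}
\qquad(i\le j).
\end{equation}
For $i<j$, using (c) and \eqref{eq:exp}, we deduce that on $U_j$
\begin{equation}\label{eq:change}
|R^j-R^{j-1}|+|E_i^j-E_i^{j-1}|\lesssim\eta_j^{34},\qquad
|G_i^j-G_i^{j-1}|\lesssim\eta_j^{14}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:induction}]
Assume that the construction is done up to $j-1$, and write $\eta=\eta_j$ and
$\ell=\ell_j$. Unless otherwise stated, quantities are evaluated at $a_{j-1}$.

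\medskip\noindent\textbf{Step 1. Eight candidates for the words.}
Let $v_j$ be the shortest prefix of $\omega_{j-1}$ with
$|u_{v_j}|\le\eta^{34}$. Let $q$ be one of the words in (H4). Put $w=v_jq^l$,
with $l$ maximal such that $|u_w|\ge M|\lambda|^{k_j}$. Then
\[
|u_w|\asymp\eta^{35},\qquad l=\ell/\log|\mu_q|+O(1).
\]
Lemma \ref{l:double}, applied to $h_j$ and $w$, gives $\xi$ and $\xi'$. Let $v$
be the shortest prefix of $\xi$ with $|u_v|\le\eta^{14}$, and $k_{j+1}$ the
least integer with $|\lambda|^{k_{j+1}}\le\eta_{j+1}^{35}$. Set
\[
\omega_j=w\xi',\qquad c_{j+1}=w\,v\,1\,0^{k_{j+1}}.
\]
By (H2),
$|\mu|^{-k_{j+1}}\ge|\lambda|^{k_{j+1}/100}\gtrsim\eta^{0.6125}$. Hence
$\eta^{49.6125}\lesssim|u_{c_{j+1}}|\lesssim\eta^{49}$. With (H2) this gives
(b), and (c) is clear. Moreover $\|g_j^j-g_{w\xi}\|\lesssim|u_{wv}|\lesssim
\eta^{49}$ and $|u_ws_w|\le\eta^{49}$. By the choice of $\xi$ and $\xi'$,
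\begin{equation}\label{eq:almost}
G_j^j(a_{j-1})=O(\eta^{14}).
\end{equation}

\medskip\noindent\textbf{Step 2. Choice of $q$.}
Write $E_j^j-R^j=S-T$, where
\[
S=V(h_j,g_j^j)-V(h_*,g_j^j),\qquad T=V(h_*,g_{\omega_j})-V(h_*,g_j^j).
\]
By Lemma \ref{l:words}(4), the holomorphic functions $S/\lambda^{k_j}$ and
$T/u_w$ are bounded on all of $\Lambda_0$. So $G_j^j=O(1)$ on $U_j$, and the
Cauchy estimates give, at $a_{j-1}$,
\[
\dd S=S\,k_j\,\dd\log\lambda+O(\eta^{35}),\qquad
\dd T=T\,\dd\log u_w+O(\eta^{35}).
\]
At this point $|S|\asymp\eta^{35}$ by \eqref{eq:sep}, and $T=S+O(\eta^{49})$ by
\eqref{eq:almost}. Lemma \ref{l:words}(3) then yields
\[
\theta_j=\eta^{-35}S\cdot\big(\Theta+\nu_q(a_0)\big)+o(1),\qquad
\Theta=\ell^{-1}\big(k_j\,\dd\log\lambda-\dd\log u_{v_j}\big).
\]
The form $\Theta$ does not depend on $q$. By (H4), the differences
$\nu_q(a_0)-\nu_{q'}(a_0)$ span a space of dimension $7$. By compactness of the
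Grassmannian, there is $\delta>0$ such that every subspace of dimension at most
$6$ is at distance at least $2\delta$ from one of these differences. It is then
at distance at least $\delta$ from one of the forms $\Theta+\nu_q(a_0)$. The
span in (d) has dimension at most $6$, so (d) holds for some $q$, which we now
fix.

\medskip\noindent\textbf{Step 3. Correction of the parameter.}
On the unit ball, consider the map
\[
\Psi(\zeta)=\big(\ell R^j,(G_i^j)_{i\in I_j}\big)(a_{j-1}+\zeta/\ell).
\]
By (e) at the previous step, \eqref{eq:change} and \eqref{eq:almost}, we have
$\Psi(0)=O(\eta^{14})$. By (d) and \eqref{eq:change}, $\Psi$ is bounded.

For $i\in I_j$, the function $G_i^i$ is bounded on $U_i$, we have
$\ell_i|a_{j-1}-a_{i-1}|=o(1)$, and $G_i^j-G_i^i=o(1)$ on $U_j$. By the Cauchy
estimates, the rows of $\Psi'(0)$ are
\[
\theta_0+o(1)\qquad\text{and}\qquad(4/7)^{j-i}\theta_i+o(1)\quad(i\in I_j).
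\]
The forms $\theta_0$ and $(\theta_i)_{i\in I_j}$ are bounded, and there are at
most seven of them. By (d), each is at distance $\gtrsim1$ from the span of the
preceding ones. So $\Psi'(0)$ has a right inverse of norm $O(1)$. By the inverse
function theorem, $\Psi$ vanishes at some $\zeta=O(\eta^{14})$. The parameter
$a_j=a_{j-1}+\zeta/\ell$ satisfies (e), and also (a) since $\ell$ is large.
\end{proof}

\subsection{Following the orbit}\label{ss:orbit}
We now fix the parameter $a_\infty=\lim a_j$ and write $f=f_{a_\infty}$. This
parameter belongs to every $U_j$, and it tends to $a_0$ as $\ell_0\to\infty$. By
\eqref{eq:change-g} the limits $g_i=\lim_jg_i^j$ exist. With
$x_i=\hat x(h_i,g_i)$, we have
\[
g_i=A_{c_{i+1}}(x_{i+1},\cdot).
\]
The function $E_i^{i+5}$ vanishes at $a_{i+5}$, and
$|a_\infty-a_{i+5}|\lesssim\eta_{i+6}^{14}$. By \eqref{eq:change} and
\eqref{eq:exp},
\begin{equation}\label{eq:final}
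|V(h_i,g_i)|\lesssim\eta_{i+6}^{14}\le\eta_i^{402}.
\end{equation}
For $i\ge2$, consider the non-empty connected open sets
\[
\mathcal B_i=\big\{(x,B_{c_i}(x,y)):|x-x_i|<\eta_i^{200},\ y\in D\big\}.
\]

\begin{lem}\label{l:trap}
The fold $\Phi$, followed by the branch $c_{i+1}$, maps $\mathcal B_i$ into
$\mathcal B_{i+1}$.
\end{lem}

\begin{proof}
By (b), a point of $\mathcal B_i$ has the form $(x,h_i(x)+O(\eta_i^{400}))$. Let
$(x',y')$ be its image by $\Phi$. Since $x_i$ is the critical point of $\Delta$
for the pair $(h_i,g_i)$, \eqref{eq:final} gives
\[
x'-g_i(y')=V(h_i,g_i)+O(|x-x_i|^2)+O(\eta_i^{400})=O(\eta_i^{400}).
\]
Consider the disc of centre $x_{i+1}$ and radius
$\eta_{i+1}^{200}=\eta_i^{350}$. By (b) and Koebe's theorem, its image by
$A_{c_{i+1}}(\cdot,y')$ contains a disc of centre $g_i(y')$ and radius
$\gtrsim\eta_i^{399.7}$. So $x'=A_{c_{i+1}}(x'',y')$ for some $x''$ with
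$|x''-x_{i+1}|<\eta_{i+1}^{200}$. The branch $c_{i+1}$ sends $(x',y')$ to
$(x'',B_{c_{i+1}}(x'',y'))\in\mathcal B_{i+1}$.
\end{proof}

\subsection{End of the proof of Theorem \ref{th:main}}\label{ss:end}
By Lemma \ref{l:trap}, we have $f^n(\mathcal B_2)\subset D^2$ along a sequence
of times with bounded gaps. By Montel's theorem, $\mathcal B_2$ lies in a Fatou
component $\Omega$.

Let $N_i$ be the time at which the orbit of $\mathcal B_2$ reaches
$\mathcal B_i$. Along a subsequence, the sets $\mathcal B_i$ shrink to a point
$z_0$ of $W^u_\loc(p)$. It is close to $(x_*,h_*(x_*))$, so $z_0\ne p$. Let $z_l$
be its $l$-th preimage by the branch $0$. Then $z_l\ne p$ and $z_l\to p$. The
word $c_i$ ends with $k_i$ zeros and $k_i\to\infty$. Hence, for each $l$, the
maps $f^{N_i-ln_0}$ converge to $z_l$ on $\mathcal B_2$ along our subsequence.

Suppose that $f^m(\Omega)$ and $f^{m+n}(\Omega)$ lie in the same Fatou component
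$\Omega'$, for some $m\ge0$ and $n\ge1$. The maps $f^{N_i-ln_0-m}$ converge to
$z_l$ on the open set $f^m(\mathcal B_2)$. By normality they converge to $z_l$
on $\Omega'$. Evaluating them at a point of $f^{m+n}(\mathcal B_2)$ gives
$f^n(z_l)=z_l$. So the saddle $p$ is a non-isolated fixed point of $f^{nn_0}$,
which is impossible. Therefore $\Omega$ is wandering.\qed

\section{Proof of Corollaries \ref{cor:tangency}--\ref{cor:end}}\label{s:cor}

We have to check (M). For automorphisms we adapt the argument used by
Gorbovickis \cite{Gor} for polynomials. It relies on the following monodromy
theorem of Bousch and Schleicher, stated in this form in
\cite[Theorem 2.1]{GT}. For every $N$, each permutation of the points of period
at most $N$ of $z^d$ which commutes with the dynamics is induced by a loop in
the family $z^d+c$, along which these points stay simple.

\begin{lem}\label{l:M}
If \eqref{eq:deg} holds, then $\hd$ satisfies {\rm(M)}.
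\end{lem}

\begin{proof}
We enlarge $\hd$ by allowing the $b_i$ to vanish. The fixed points of $f^n$
correspond to the $nr$-periodic solutions of $x_{i+1}=P_i(x_i)-b_ix_{i-1}$, the
indices of $P_i$ and $b_i$ being read modulo $r$. These equations have no
solution at infinity. So there are $d^n$ solutions with multiplicity, and they
are locally bounded in the parameter. They are all simple for the map $f_\circ$
given by $P_i=x^{d_i}$ and $b_i=0$.

Among infinitely many cycles we can choose eight with arbitrarily large periods.
Suppose that $\dd\mu_1\wedge\dots\wedge\dd\mu_8\equiv0$ for them. The trace of
the differential along a cycle of period $n$ is $\mu+b^n/\mu$. So the
differentials of the eight traces with respect to $(P_1,\dots,P_r)$ are
everywhere dependent. This property is preserved by analytic continuation in the
connected set where the periodic points of the relevant periods are simple. We
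continue the cycles to $f_\circ$, and then along loops obtained by adding a
constant to $P_r$. When the $b_i$ vanish, the traces are the multipliers for
$P_r\circ\dots\circ P_1$. By the monodromy theorem, \emph{any} eight distinct
cycles of $z^d$ with the chosen periods have multipliers with dependent
differentials.

Let $1\le m<d_i$. Adding a small multiple of $x^{d_i-m}$ to $P_i$ changes $z^d$,
to first order, into $z^d(1+\eps z^{-e})$, with $e=md_1\cdots d_{i-1}$. By
\eqref{eq:deg} we obtain at least eight distinct exponents $e\in[1,d-1]$. For a
cycle $(z_j)$ on the unit circle, the derivatives at $\eps=0$ satisfy
$\dot z_{j+1}/z_{j+1}=d\,\dot z_j/z_j+z_j^{-e}$. Therefore
\[
\frac{\dot\mu}{\mu}
=\sum_j\Big((d-1)\frac{\dot z_j}{z_j}+\frac{d-e}{d}z_j^{-e}\Big)
=-\frac ed\sum_jz_j^{-e}.
\]
The exponents are distinct modulo $d-1$. So there are eight $(d-1)$-th roots of
unity $\zeta$ for which the vectors $(\zeta^{-e})_e$ are independent. The point
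$\zeta\exp(2\pi i/(d^n-1))$ has exact period $n$, and the average of $z^{-e}$
over its cycle tends to $\zeta^{-e}$ as $n\to\infty$. For any eight large
periods, we thus get eight distinct cycles whose multipliers have independent
differentials. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tangency}]
By the Kupka--Smale theorem of \cite{BHI}, a generic map of $\hd$ has only
hyperbolic cycles and no homoclinic tangency. So the tangency of $f$ is not
persistent. By \cite[Corollary A.2]{Duj}, in a family of dissipative polynomial
automorphisms of constant dynamical degree, a parameter with a non-persistent
homoclinic tangency is a limit of parameters with a generic one. The
corresponding saddle is dissipative because $|b|<1$. Like every saddle of a map
of $\hd$, it has a transverse homoclinic orbit \cite[Section 9]{BLS}. Lemma
\ref{l:M} and Theorem \ref{th:main} now apply.
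\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bif}]
By \cite{DL}, homoclinic tangencies are dense in the bifurcation locus of any
moderately dissipative family. The first assertion thus follows from Corollary
\ref{cor:tangency}. By \cite{BHI} a semi-parabolic cycle is not persistent, so a
map with such a cycle is in the bifurcation locus.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:end}]
The moduli space of $\End_d(\ptwo)$ has dimension $N=3\binom{d+2}{2}-9\ge9$. By
\cite[Theorem 1.2]{GT}, any $N$ eigenvalues attached to distinct cycles of
period at least $5$ are algebraically independent on $\End_d(\ptwo)$. Their
differentials are then generically independent. There are finitely many cycles
of each period, so (M) holds and Theorem \ref{th:main} applies.
\end{proof}

\section{Proof of Corollary \ref{cor:open}}\label{s:open}

We need Buzzard's theorem \cite{Buz} with some control on the degrees and on the
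unfolding. For completeness we prove the required version, using his idea of
Cantor sets made of squares.

\begin{prop}\label{p:robust}
For all sufficiently large $d_1,d_2,d$, each of $\mathcal H_{(d_1,d_2)}$ and
$\End_d(\ptwo)$ contains a non-empty open set in which a dense set of maps has a
dissipative saddle with a transverse homoclinic orbit and a generic homoclinic
tangency.
\end{prop}

\begin{proof}
\textbf{Step 1. A piecewise defined model.}
Let $D$ be the square $\{|\re\,x|<1,\ |\im\,x|<1\}$ and $m=100$. A grid cuts $D$
into $m^2$ squares $e+D/m$, and $0$ is one of its vertices. Fix $s<u<1/m$ with
$1-ms<10^{-20}$, and a square $D'\Supset D$ with $u\overline{D'}\subset D/m$.
Let
\[
f_a(x,y)=\Big(\frac{x-\beta_a(y_1)}{u},\,y_1\Big),\qquad y_1=sy+\alpha(x),
\]
where $\alpha=\beta_a=e$ near each square $e+u\overline{D'}$. Section
\ref{s:prelim} applies to such locally defined maps. We get a system whose
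letters are the centres $e$, with $A_e=e+ux$ and $B_e=e+sy$. We take $(1+i)/m$
as the letter $0$, and any other centre as the letter $1$. The saddle
$p=(x_p,y_p)$ is dissipative since $s<u$.

On a small disc around $0$ we set $\alpha(x)=x-sy_p$ and
$\beta_a(y)=y-u(y^2+x_p+a)$. Near $(0,y_p)$ we then have
\[
f_a(x,y)=\big(x_p+a+y_1^2-\tfrac su(y-y_p),\,y_1\big),\qquad y_1=x+s(y-y_p).
\]
This is a fold at $a=0$. On constant graphs,
\begin{equation}\label{eq:model}
V(y,x)=a-(x-x_p)-\tfrac su(y-y_p).
\end{equation}

\medskip\noindent\textbf{Step 2. Robustness.}
Let $f$ be a holomorphic map, uniformly close to $f_0$ on a fixed neighbourhood
of the closures of the domains of the branches and of $(0,y_p)$. Consider words
$v$ ending, and $w$ beginning, with a fixed long block of the letter $0$, and
put $W(x,y)=V(v_*y,w^*x)$. As $f\to f_0$ we have, uniformly in $v$ and $w$,
\[
\frac{\partial_xW}{u_w}\to-1,\qquad\frac{\partial_yW}{s_v}\to-\frac su,\qquad
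\frac{u_{we}}{u_w}\to u,\qquad\frac{(we)^*x-w^*(e+ux)}{u_w}\to0,
\]
and the last two statements have symmetric versions for $v$. Indeed, these
quantities are holomorphic in $f$ and take the stated values at $f_0$. By
Section \ref{s:prelim} they are uniformly bounded on a fixed ball around $f_0$,
so the Schwarz lemma applies.

Say that $(v,w)$ is \emph{linked at scale $r$} if $r/|u_w|$ and $r/|s_v|$ lie in
$[m^{-4},m^{-2}]$, and $W$ has a zero $(x,y)\in D^2$ with
\[
\dist(x,\partial D)\ge r/|u_w|,\qquad\dist(y,\partial D)\ge r/|s_v|.
\]
Fix large $k,n$ with $1/11\le s^k/u^n\le11$. For $f$ close to $f_0$, the pair
$(0^k,0^n)$ is linked at scale $m^{-3}u^n$, with a zero near $p$. We claim that
a pair linked at scale $r$ becomes linked at scale $r'=r/40$ after adding at
most one letter to the left of $v$ and at most one to the right of $w$.

Use the coordinates $X=u_w(x'-x)/r$ and $Y=s_v(y'-y)/r$ around the given zero.
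The zero set of $W$ contains a graph over $\{|X|\le1/2\}$ which is
$10^{-3}$-close to $Y=-X$. In each coordinate, at most two lines of the grid
meet the unit disc. The $1/15$-neighbourhoods of four lines cover an area at
most $8/15<\pi/4$ of the disc $\{|X|\le1/2\}$. So $W$ has a zero $(x',y')$ such
that $x'$ and $y'$ are at distance at least $2r'/|u_w|$ and $2r'/|s_v|$ from the
grid, respectively.

If $r'/|u_w|<m^{-4}$, we replace $w$ by $we$ and $x'$ by $(x'-e)/u$, where
$x'\in e+D/m$. We do the same for $v$ and $y'$. For the resulting words, both
ratios $r'/|u_w|$ and $r'/|s_v|$ lie in $[m^{-4},m^{-2}]$. The distances of the
resulting point to $\partial D$ are at least $3/2$ times these ratios. The value
of the new function $W$ at this point is $o(r')$ as $f\to f_0$, uniformly in the
words. A correction of $x'$ by $o(r'/|u_w|)$ gives a zero, which proves the
claim.

Iterating the claim, we find longer and longer words $v,w$ for which $W$
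vanishes somewhere. By Lemma \ref{l:words}(4), along these words
\begin{equation}\label{eq:tozero}
V\big((1v)_*h_*,(w1)^*g_*\big)\to0 .
\end{equation}

\medskip\noindent\textbf{Step 3. Algebraic families.}
By Runge's theorem, we can approximate $\alpha$, $\beta_0$ and
$\partial_a\beta_a$ by polynomials. After adding small terms of high degree to
the first two, we obtain a family $\tilde f_a$ which is as close to $f_a$ as we
wish, for $a$ in a fixed small disc. It is the composition of the maps
$(\alpha(x)+sy,x)$ and $((y-\beta_a(x))/u,x)$. So it lies in
$\mathcal H_{(d_1,d_2)}$, where $d_1$ and $d_2$ are any large integers. For any
large $d$, adding $\eps(x^d,y^d)$ to one such family gives a family in
$\End_d(\ptwo)$.

In both cases, let $f$ be close to the map of parameter $0$. Translating the
coefficients, we get a family through $f$ which is still close to $(f_a)$. In
this family, the left-hand side of \eqref{eq:tozero} is a function of $a$. By
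\eqref{eq:model} and the Schwarz lemma as above, its derivative is close to $1$,
uniformly in $v$ and $w$. By \eqref{eq:tozero}, these functions have simple
zeros arbitrarily close to $a=0$. These zeros are generic homoclinic tangencies
of $p$. The letter $1$ provides a transverse homoclinic orbit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:open}]
By Section \ref{s:cor}, both spaces satisfy (M) in large degree. So Theorem
\ref{th:main} applies at a dense set of parameters of the open sets given by
Proposition \ref{p:robust}.
\end{proof}

\end{document}
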